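\documentclass[11pt]{article}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{condition}{Condition (A)}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\ind}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\condA}{\textnormal{\textbf{(A)}}}
\renewcommand{\d}{\mathop{}\!\mathrm d}
\title{Pathwise uniqueness for stochastic heat equations\\
in dimension $d\ge2$ with a nondegenerate\\
diffusion coefficient of any H\"older order}
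\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $d\ge2$, and let the noise be white in time with spatial covariance
$|x-y|^{-\alpha}$, $0<\alpha<2$. We show that the stochastic heat equation on
$\R^d$ has a pathwise unique strong solution if its diffusion coefficient is
nondegenerate and its coefficients are H\"older continuous of any order
$\gamma>0$, subject to growth bounds. The best earlier condition, due to Rippl
and Sturm, does not use nondegeneracy and reads $\gamma>1/2+\alpha/4$.
Our theorem goes below the Yamada--Watanabe exponent $1/2$, where the
corresponding statement for ordinary stochastic equations is false, and it
holds for systems. For bounded coefficients the solution is Lipschitz in the
initial function and in the coefficients. The proof rests on a spatial
decorrelation estimate for the linearized equation, obtained from a
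localized integration by parts and an induction on scales.
\end{abstract}

\section{Introduction and main results}

The object of this paper is the equation
\begin{equation}\label{eq:spde}
 \partial_t u_t(x)=\tfrac12\Delta u_t(x)+b(t,x,u_t(x))
   +\sigma(t,x,u_t(x))\dot W(t,x),\qquad t>0,\ x\in\R^d.
\end{equation}
The unknown takes values in $\R^m$, and $b$ and $\sigma$ are Borel functions
with values in $\R^m$ and $\R^{m\times m}$. Initial functions are
deterministic, bounded and continuous. The $m$ components of $\dot W$ are
independent centered Gaussian noises with the Riesz covariance
\begin{equation}\label{eq:riesz}
 \E[\dot W^i(t,x)\dot W^i(s,y)]=\delta(t-s)\,|x-y|^{-\alpha},
 \qquad 0<\alpha<2\wedge d .
\end{equation}

When $d\ge2$, white noise is too rough to give function-valued solutions, and
\eqref{eq:riesz} is the standard substitute. Dalang \cite{Dalang} established
well-posedness for Lipschitz coefficients in this range of $\alpha$. Equations
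with colored noise and less regular coefficients arise from population
models in a random environment; see Sturm \cite{Sturm}.

The pathwise theory below the Lipschitz class concerns the scalar case $m=1$.
It starts from the theorem of Yamada and Watanabe \cite{YW} on one-dimensional
stochastic differential equations with a $\gamma$-H\"older diffusion
coefficient, $\gamma\ge1/2$. For space-time white noise in $d=1$, the
threshold is $3/4$. Uniqueness above it is due to Mytnik and Perkins \cite{MP},
nonuniqueness below it to Mueller, Mytnik and Perkins \cite{MMP}, and
uniqueness at the endpoint to Li, Xiong and Yang \cite{LXY}. Li and Sun
\cite{LS} have since shown that pathwise uniqueness fails even for the density
of super-Brownian motion. For the noise \eqref{eq:riesz}, Mytnik, Perkins and
Sturm \cite{MPS} obtained pathwise uniqueness when $\gamma>(1+\alpha)/2$.
Rippl and Sturm \cite{RS} improved this to
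\begin{equation}\label{eq:RS}
 \gamma>\tfrac12+\tfrac\alpha4,
\end{equation}
which confirmed \cite[Conjecture~1.6]{MP}.

These uniqueness theorems allow $\sigma$ to vanish, and the counterexamples in
\cite{MMP,LS} are built at a zero of $\sigma$. This suggests a question.

\smallskip\noindent
\emph{Can nondegeneracy of $\sigma$ take the place of regularity in the
problem of pathwise uniqueness?}
\par\smallskip

For ordinary stochastic equations, the answer in the H\"older scale is
negative. Barlow \cite{Barlow} found, for each $\gamma<1/2$, a uniformly
positive $\gamma$-H\"older coefficient for which there is no strong solution.
For the heat equation, nondegeneracy is known to help with uniqueness in law.
Han \cite{Han} proved it for every $\gamma>0$ for the scalar equation with
white noise on the circle.

We show that in dimension $d\ge2$ nondegeneracy removes the pathwise threshold
altogether. Every $\gamma>0$ is admissible, for every $\alpha\in(0,2)$ and every
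$m$. The only restriction on $\gamma\in(0,1]$, assumed from now on, is
\begin{equation}\label{eq:gamma}
 (2-\alpha)\gamma>2-d,
\end{equation}
and it is void when $d\ge2$. Write $f\coloneqq(b,\sigma)$.

\begin{condition}
There are $K_0\ge1$ and $k_0\ge0$ with the following properties for all
$t\ge0$, $x\in\R^d$, $L\ge1$ and $|z|,|z'|\le L$.
\begin{enumerate}
\item[(i)] Growth: $|f(t,x,z)|\le K_0(1+|z|)$.
\item[(ii)] H\"older continuity: $|f(t,x,z)-f(t,x,z')|\le K_0L^{k_0}|z-z'|^\gamma$.
\item[(iii)] Nondegeneracy: $e\cdot\sigma(t,x,z)e\ge(K_0L^{k_0})^{-1}$ for all
unit vectors $e\in\R^m$.
\end{enumerate}
\end{condition}

Filtrations $(\F_t)$ are complete and right-continuous. Every noise is adapted,
and its increments after time $t$ are independent of $\F_t$. We write
$\|\cdot\|_k$ for the norm of $L^k(\Omega)$. For a random field $F$ on $\R^d$,
$\|F\|_k$ is thus the function $x\mapsto\|F(x)\|_k$. For a positive function
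$w$ we set
\[
 \|F\|_{k,w}\coloneqq\sup_{x\in\R^d}\|F(x)\|_k/w(x).
\]
Let $P_t$ be the semigroup of $\frac12\Delta$ and $p_t$ its kernel. For a
predictable field $A=(A^{b},A^{\sigma})$ with values in
$\R^m\times\R^{m\times m}$, put
\[
 \I_{s,t}(A)(x)\coloneqq\int_s^t(P_{t-r}A^{b}_r)(x)\d r
   +\int_s^t\!\int_{\R^d}p_{t-r}(x-y)A^{\sigma}_r(y)\,W(\d r,\d y),
\]
with the stochastic integral of \cite{Walsh,Dalang}. We abbreviate
$f(r,\cdot,u_r(\cdot))$ to $f(u_r)$, and write $f(u)$ for the corresponding
space-time field.

\begin{definition}[Solutions]
A \emph{solution} of \eqref{eq:spde} is a jointly continuous adapted field $u$,
on a filtered space carrying $W$, such that
$\sup_{t\le T}\|u_t\|_{2,1}<\infty$ for all $T$ and
\[
 u_t(x)=(P_tu_0)(x)+\I_{0,t}(f(u))(x)\qquad\text{a.s. for each }(t,x).
\]
It is \emph{strong} if it is adapted to the augmented filtration of $W$.
\emph{Pathwise uniqueness} means that two solutions which share the filtered
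space, the noise and the initial function are indistinguishable.
\end{definition}

\begin{theorem}\label{thm:main}
Let $d\ge2$, $0<\alpha<2$ and $0<\gamma\le1$, or more generally assume
\eqref{eq:riesz} and \eqref{eq:gamma}. Under \condA{}, equation \eqref{eq:spde}
has a strong solution for each bounded continuous $u_0$, and pathwise
uniqueness holds. In particular, the law of $(u,W)$ is unique.
\end{theorem}

Scalar examples are $\sigma(z)=1+|z|^\gamma$ and the nowhere differentiable
function $\sigma(z)=1+\sum_{n\ge1}2^{-n\gamma}(1+\cos(2^nz))$, for any
$\gamma\in(0,1)$. Note that the drift need not be Lipschitz and that no
continuity in $(t,x)$ is required.

The theorem is deduced from a quantitative result for coefficients such that,
for some $K\ge1$, all $t,x,z,z'$ and all unit vectors $e$,
\begin{equation}\label{eq:K}
 |f|\le K,\qquad |f(t,x,z)-f(t,x,z')|\le K|z-z'|^\gamma,\qquad
 e\cdot\sigma e\ge K^{-1}.
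\end{equation}

\begin{theorem}\label{thm:stability}
Assume \eqref{eq:gamma} and \eqref{eq:K}. Then \eqref{eq:spde} has a pathwise
unique strong solution $u$. Moreover, let $v_0$ be bounded and continuous, and
let $v,V$ be predictable fields on $[0,T]\times\R^d$ with
\[
 v_t=P_tv_0+\I_{0,t}(f(v)+V),\qquad \sup_{t\le T}\|V_t\|_{2,1}<\infty .
\]
If $w\equiv1$ or $w(x)=\e^{|x|}$, then, with $c=c(d,m,\alpha,\gamma)$,
\begin{equation}\label{eq:stability}
 \sup_{t\le T}\|u_t-v_t\|_{2,w}\le\e^{cK^c(1+T)}
 \Bigl(\|u_0-v_0\|_{2,w}+\sup_{t\le T}\|V_t\|_{2,w}\Bigr).
\end{equation}
\end{theorem}

This is the estimate one would have for Lipschitz coefficients. As an
application, fix a step $\delta\le1$, put $[r]=\delta\lfloor r/\delta\rfloor$,
and let $v$ be the exponential Euler scheme obtained by replacing $f(v_r)$ with
$f(P_{r-[r]}v_{[r]})$. By \eqref{eq:bdg} below, the resulting $V$ is of order
$\delta^{\gamma(2-\alpha)/4}$. Hence the scheme converges strongly at this rate.

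Our results do not cover coefficients with zeros, for which \eqref{eq:RS} is
not improved here. We also use the form of the kernel in \eqref{eq:riesz},
and not only an upper bound on it.

\subsection{The spatial decorrelation method}

Li, Xiong and Yang \cite{LXY} compare the difference of two solutions with a
linear equation on short intervals, and control that equation by positivity.
We also compare on short intervals, but we control the linear equation by
cancellation in space.

Put $H\coloneqq1-\alpha/2\in(0,1)$. In time $\ell^2$ the noise moves the
solution by about $\ell^H$. Suppose that $f$ is smooth. The derivative $J$ of
the solution with respect to its initial value satisfies
\[
 J_t=P_{t-s}J_s+\I_{s,t}(A),\qquad A=\nabla f(u)J .
\]
We need a bound for $J$ that does not involve $\nabla f$. The variance of
$\I_{s,t}(A)$ is governed by $|y-y'|^{-\alpha}\,\E[A_r(y)\cdot A_r(y')]$, so it
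is enough to estimate this expectation for $y\ne y'$.

\smallskip\noindent\emph{Step 1.}
The effect of $J$ at the single point $(r,y)$ can be reproduced by shifting the
noise in a parabolic neighborhood of size $\ell$. The shift has norm
$O(\ell^{-H})$, while $f(u_r(y))$ fluctuates by $O(\ell^{H\gamma})$. After an
integration by parts, the average of $A_r(y)$ over the noise at scales below
$\ell$ is therefore $O(\ell^{-H(1-\gamma)})$.

\smallskip\noindent\emph{Step 2.}
Scales much smaller than $|y-y'|$ contribute almost independently to $A_r(y)$
and $A_r(y')$. Up to an arbitrarily small loss in the exponent, this gives
\[
 |y-y'|^{-\alpha}\,\bigl|\E[A_r(y)\cdot A_r(y')]\bigr|
 \lesssim|y-y'|^{-\alpha-2H(1-\gamma)}=|y-y'|^{-(2-2H\gamma)} .
\]
Thus $J$ behaves as if it were driven by a Riesz noise of index $2-2H\gamma$.
This index is below $2\wedge d$ exactly when $\gamma>0$ and \eqref{eq:gamma}
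holds.

\smallskip
Both steps require bounds on $J$ and on its dependence on distant noise. We
assume these on intervals of length $h$ and prove them on intervals of length
$2h$.

Several ingredients have antecedents. Step 1 is a local form of the formula of
Bismut \cite{Bismut} and Elworthy and Li \cite{EL}. Its control is applied in
stages and leaves a decaying residual, as in Hairer and Mattingly \cite{HM}.
The decay comes from improved regularity near a zero, which is also the
mechanism of \cite{MPS}. Han \cite{Han} uses the fact that oscillations of
$\sigma$ produce cancellation in space to prove uniqueness in law, by means of
Gaussian expansions. Comparing an arbitrary solution with a regular flow
restarted along it is a device of Davie \cite{Davie} and Shaposhnikov
\cite{Shap}. A gain in the regularity required of a nondegenerate diffusion
coefficient was found for fractional Brownian equations by Matsuda and
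Perkowski \cite[Section~5]{MaPe}.

\section{The linearized estimate}\label{sec:linear}

In this section $f$ satisfies \eqref{eq:K} and has bounded first and second
derivatives in $z$. The letter $C$ denotes constants bounded by $cK^c$, where
$c$ depends only on $d,m,\alpha,\gamma$. Constants that may also depend on the
derivative bounds are written $C_f$.

By \eqref{eq:gamma} we can fix $\nu\in(0,H\gamma)$ so small that
\[
 \kappa_1\coloneqq H(1-\gamma)+\nu\quad\text{and}\quad
 \kappa\coloneqq\frac{\kappa_1}{1-\nu}
 \qquad\text{satisfy}\qquad \kappa<H,\quad\alpha+2\kappa<d .
\]
Put $\eta\coloneqq(H-\kappa)/4$ and $p\coloneqq2/\eta>8$.

A \emph{$\tau$-weight} is a positive function with
$w(x)\le w(y)\e^{|x-y|/\sqrt\tau}$ for all $x,y$. It is then a $\tau'$-weight
for every $\tau'\le\tau$. Sums and geometric means of $\tau$-weights are
$\tau$-weights. Let $Q_\tau$ be convolution with the probability density
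proportional to $\e^{-4|x|/\sqrt\tau}$, and let $Q_0$ be the identity. On
nonnegative functions, and for $\tau$-weights $w$,
\begin{equation}\label{eq:kernels}
 P_\tau\le CQ_\tau,\quad Q_\tau Q_{\tau'}\le CQ_{\tau+\tau'},\quad
 Q_\tau w^2\le Cw^2,\quad P_\tau w^j\le Cw^j\ \ (1\le j\le4).
\end{equation}
Only the second bound needs comment. If $\tau'\le\tau$, the density of
$Q_\tau$ is at most $2^{d/2}$ times that of $Q_{\tau+\tau'}$. A shift by $y$
multiplies the latter by at most $\e^{4|y|/\sqrt{2\tau'}}$, whose integral
against the density of $Q_{\tau'}$ is a finite constant. We use
\eqref{eq:kernels} freely.

We decompose the noise into scales in the usual way. Fix a radial probability
density $\varphi\in C_c^\infty(B(0,1))$ and let
$\varphi_\rho=\rho^{-d}\varphi(\cdot/\rho)$. On
$E\coloneqq\R^d\times(0,\infty)$ take
$\mu(\d a,\d\rho)=c_0\rho^{d-\alpha-1}\d a\d\rho$. By scaling, $c_0$ can be
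chosen so that
\[
 \int_E\varphi_\rho(x-a)\varphi_\rho(y-a)\,\mu(\d a,\d\rho)=|x-y|^{-\alpha}.
\]
Thus $(\iota\psi)(a,\rho)\coloneqq(\varphi_\rho*\psi)(a)$ is an isometry from
the Hilbert space of the Riesz covariance into $L^2(\mu)$. Enlarge the
probability space by an independent $\R^m$-valued white noise $\xi^0$ with
intensity $\d t\,\mu$. Then
$\xi_t(g)\coloneqq W_t(\iota^*g)+\xi^0_t(g-\iota\iota^*g)$ is a white noise
of the same kind, and
\begin{equation}\label{eq:Wxi}
 W_t(\psi)=\xi_t(\iota\psi).
\end{equation}
We therefore work on a filtered space with a finite family $\Xi$ of independent
white noises on $\R_+\times E$, whose future increments are jointly independent
of $\F_t$. One member $\xi$ defines $W$ by \eqref{eq:Wxi}. All statements below
are made for all such spaces. For $\varrho>0$ set
\[
 \cG_t^\varrho\coloneqq\F_t\vee
 \sigma\bigl(\Xi\text{ restricted to }\R_+\times\R^d\times(\varrho,\infty)\bigr).
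\]

We recall the Lipschitz theory. An \emph{initial value at time $s$} is an
$\F_s$-measurable field $u_s$ with $\int|u_s(x)|\e^{-|x|}\d x<\infty$ a.s.
Picard iteration gives a unique solution $u_t=\Phi_{s,t}u_s$ of
$u_t=P_{t-s}u_s+\I_{s,t}(f(u))$. Let $\X_q$ be the space of $\F_q$-measurable
fields with $\|F\|_{2,1}<\infty$. For $q\ge s$ and $F\in\X_q$, let
$J_r=U_{q,r}F\in\X_r$ solve
\[
 J_r=P_{r-q}F+\I_{q,r}(\nabla f(u)J),\qquad\text{and put}\quad
 R_{q,r}\coloneqq U_{q,r}-P_{r-q}.
\]
Both $u$ and $J$ are measurable functions of their initial values and the later
noise increments. Uniqueness gives the flow property of $\Phi$ and $U$, and the
stochastic Fubini theorem gives Duhamel's formula for $U$. Solutions are
differentiable in $L^2$ with respect to a parameter in the initial value or in
the drift, since the difference quotients solve linear equations with bounded
coefficients that converge in probability. In particular, let $F\in\X_s$, let
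$u^\vartheta=\Phi_{s,\cdot}(u_s+\vartheta F)$, and let $U^\vartheta$ be the
linearization along $u^\vartheta$. Then
\begin{equation}\label{eq:ftc}
 u^1_t-u^0_t=\int_0^1U^\vartheta_{s,t}F\d\vartheta,\qquad
 f(u^1_t)-f(u^0_t)=\int_0^1\nabla f(u^\vartheta_t)U^\vartheta_{s,t}F\d\vartheta .
\end{equation}

The next definition measures the dependence on distant noise.

\begin{definition}[Coupled pairs]\label{def:pair}
Let $O=B(x_0,\varrho_0)$, and let $D\subset E$ be a Borel set such that
$B(a,\rho)\cap O=\emptyset$ for all $(a,\rho)\in D$. Let $\xi'$ be a second
member of $\Xi$, and put $\hat\xi=\ind_{D^c}\xi+\ind_D\xi'$. A \emph{coupled
pair} on $[s,t]$ consists of solutions $u,\hat u$ driven by $\xi,\hat\xi$ with
$u_s=\hat u_s$. Objects built from $(\hat u,\hat\xi)$ carry a hat. With
$\tau=t-s$, define the $\tau$-weights
\[
 \beta(x)\coloneqq\exp\bigl(-(\varrho_0-|x-x_0|)^+/\sqrt\tau\bigr),\qquad
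 \zeta\coloneqq\tau+\beta^{\nu/2}.
\]
Let $\omega$ be the smallest constant such that
\[
 \|(U_{q,r}-\hat U_{q,r})F\|_{2,w\zeta}\le\omega\|F\|_{p,w}
\]
for all $s\le q<r\le t$, all $F\in\X_q$ and all $(r-q)$-weights $w$.
\end{definition}

The noises $W$ and $\hat W$ agree on $O$. Hence
\begin{equation}\label{eq:agree}
 (\I-\hat\I)_{q,r}(A)=(\I-\hat\I)_{q,r}(\ind_{O^c}A),\qquad
 \ind_{O^c}\le\beta\le\zeta .
\end{equation}
Exchanging $\xi$ and $\xi'$ on $D$ does not change the $\sigma$-field generated
by $\Xi$ on any Borel set. Statements proved for $u$ therefore hold for
$\hat u$ with the same $\sigma$-fields.

\begin{proposition}[Linearized estimate]\label{prop:linear}
There is $h_0\in(0,1/2]$ with $1/h_0\le C$ such that the following hold
whenever $0<\tau=t-s\le h_0$.
\begin{enumerate}
\item[(i)] Along every solution, and for every $F\in\X_s$,
\[
 \|R_{s,t}F\|_2^2\le\tau^{2\eta}Q_\tau\|F\|_2^2 .
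\]
\item[(ii)] Every coupled pair on $[s,t]$ satisfies $\omega\le1$ and
\begin{equation}\label{eq:close}
 \sup_{s\le r\le t}\|u_r-\hat u_r\|_{2,\beta}\le1 .
\end{equation}
\item[(iii)] Let $w$ be a $\tau$-weight with $\inf w>0$. Let $v$ be a
predictable field on $[s,t]$ such that $v_s$ is an initial value. Suppose that,
for $s\le q<r\le t$, the defect
\[
 \mathcal E_{q,r}\coloneqq v_r-P_{r-q}v_q-\I_{q,r}(f(v))
\]
belongs to $\X_r$ and satisfies $\|\mathcal E_{q,r}\|_{2,w}\le(r-q)^{H/2}$. Then
$\|v_r-\Phi_{q,r}v_q\|_{2,w}\le2(r-q)^{H/2}$ for all such $q,r$.
\end{enumerate}
\end{proposition}

Let $\mathsf P(h)$ be the statement that (i) and (ii) hold for all $\tau\le h$.
Lemma~\ref{lem:base} gives $\mathsf P(h)$ for some $h$ that depends on the
derivatives of $f$. The later lemmas show that $\mathsf P(h)$ implies
$\mathsf P(2h)$ as long as $h\le1/C$.

We start with the estimate that turns decorrelation into a bound on $\I$. For a
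field $B=(B^{b},B^{\sigma})$ on $\R^d$ with scalar components $B^i$, write
$B\prec(\tau,\psi)$ if
\[
 \sum_i\bigl|\E[B^i(y)B^i(y')]\bigr|
 \le\bigl(|y-y'|\wedge\sqrt\tau\bigr)^{-2\kappa}\psi(y)\psi(y')
 \qquad\text{for all }y\ne y'.
\]
Since the Riesz kernel is positive definite, the formula
\[
 \N_\tau(B)(x)^2\coloneqq\E|P_\tau B^{b}(x)|^2
 +\iint\frac{p_\tau(x-y)p_\tau(x-y')}{|y-y'|^\alpha}\,
   \E[B^{\sigma}(y)\cdot B^{\sigma}(y')]\d y\d y'
\]
defines a seminorm in $B$ for each $x$. The dot denotes the entrywise scalar
product.

\begin{lemma}\label{lem:conv}
Let $0<\tau=t-s\le1$, and let $A$ and $B$ have bounded second moments.
\begin{enumerate}
\item[(i)] For $k\ge2$ there is a constant $c_k$ such that
\begin{equation}\label{eq:bdg}
 \|\I_{s,t}(A)\|_k^2\le c_k\int_s^t(t-r)^{-\alpha/2}P_{t-r}\|A_r\|_k^2\d r .
\end{equation}
\item[(ii)] We have $\|\I_{s,t}(A)\|_2^2\le2\int_s^t\N_{t-r}(A_r)^2\d r$ and
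$\N_\tau(B)^2\le C\tau^{-\alpha/2}P_\tau\|B\|_2^2$. If $B\prec(\tau',\psi)$, then
\begin{equation}\label{eq:N}
 \N_\tau(B)^2\le C\tau^{-\alpha/2}\bigl(\tau^{-\kappa}+(\tau')^{-\kappa}\bigr)
   P_\tau\psi^2 .
\end{equation}
\item[(iii)] If $A_r\prec(r-s,\psi_r)$ and $P_{t-r}\psi_r^2\le\Psi^2$ for
$s<r<t$, then $\|\I_{s,t}(A)\|_2\le C\tau^{2\eta}\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le a<d$, scaling gives
$\int p_\tau(x-y')|y-y'|^{-a}\d y'\le c_a\tau^{-a/2}$ uniformly in $x,y$. Since
$2\psi(y)\psi(y')\le\psi(y)^2+\psi(y')^2$, it follows that
\[
 \iint p_\tau(x-y)p_\tau(x-y')|y-y'|^{-a}\psi(y)\psi(y')\d y\d y'
 \le c_a\tau^{-a/2}P_\tau\psi^2(x).
\]
The case $a=\alpha$, with the Burkholder--Davis--Gundy and Minkowski
inequalities, proves (i) and the second bound in (ii). The first bound in (ii)
follows from the It\^o isometry and the Cauchy--Schwarz inequality. For
\eqref{eq:N}, use
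$(|y-y'|\wedge\sqrt{\tau'})^{-2\kappa}\le|y-y'|^{-2\kappa}+(\tau')^{-\kappa}$
and take $a\in\{0,2\kappa,\alpha,\alpha+2\kappa\}$. This is the only place where
$\alpha+2\kappa<d$ is used. Finally, (iii) follows from (ii) and
\begin{equation}\label{eq:beta}
 \int_s^t(t-r)^{-\alpha/2}\bigl((t-r)^{-\kappa}+(r-s)^{-\kappa}\bigr)\d r
 =C\tau^{H-\kappa}=C\tau^{4\eta}.
\end{equation}
The integral converges because $\alpha/2+\kappa<1$.
\end{proof}

\begin{lemma}\label{lem:base}
Let $\tau=t-s\le1$ and $k\in\{2,p\}$. Then
$\|R_{s,t}F\|_k^2\le C_f\tau^HP_\tau\|F\|_k^2$, and every coupled pair on $[s,t]$
satisfies
\[
 \sup_{s\le r\le t}\|u_r-\hat u_r\|_{2,\beta}+\omega\le C_f\tau^{H/2}.
\]
In particular $\omega<\infty$, and $\mathsf P(h)$ holds for all sufficiently
small $h>0$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:bdg} along the Picard iteration and use the semigroup property.
This gives $\|U_{s,t}F\|_k^2\le C_fP_\tau\|F\|_k^2$, and one more application
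gives the bound on $R$. For a coupled pair, with $J=U_{q,\cdot}F$ and
$\hat J=\hat U_{q,\cdot}F$, \eqref{eq:agree} gives
\begin{align}
 u_r-\hat u_r&=\I_{s,r}\bigl(f(u)-f(\hat u)\bigr)
   +(\I-\hat\I)_{s,r}\bigl(\ind_{O^c}f(\hat u)\bigr),\notag\\
 J_r-\hat J_r&=\I_{q,r}\bigl(\nabla f(u)J-\nabla f(\hat u)\hat J\bigr)
   +(\I-\hat\I)_{q,r}\bigl(\ind_{O^c}\nabla f(\hat u)\hat J\bigr).\label{eq:Jdiff}
\end{align}
The first identity, \eqref{eq:bdg} and the singular Gronwall inequality give
$\|u_r-\hat u_r\|_{2,\beta}\le C_f\tau^{H/2}$. Since $\nabla f$ is bounded and
Lipschitz, we get
$\|\nabla f(u)-\nabla f(\hat u)\|_4\le C_f\beta^{1/2}\le C_f\zeta$. If
$\|F\|_{p,w}\le1$, H\"older's inequality now yields
\[
 \|\nabla f(u)J-\nabla f(\hat u)\hat J\|_2+\|\ind_{O^c}\nabla f(\hat u)\hat J\|_2
 \le C_f\bigl(\|J-\hat J\|_2+w\zeta\bigr).
\]
The same Gronwall argument, applied to \eqref{eq:Jdiff}, bounds $\omega$. The
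weighted norms are finite a priori because $\beta$ and $\zeta$ are bounded
below. The last assertion holds since $2\eta<H$.
\end{proof}

\emph{In Lemmas~\ref{lem:Lp}--\ref{lem:defect} we assume $\mathsf P(h)$ for some
$h\le h_0$.} The number $h_0$ is decreased finitely many times, always to a
value of the form $1/C$.

\begin{lemma}\label{lem:Lp}
For $\tau=t-s\le2h$, $k\in\{2,p\}$ and $F\in\X_s$, we have
$\|R_{s,t}F\|_k^2\le C\tau^{2\eta}Q_\tau\|F\|_k^2$. Consequently, for every
$\tau$-weight $w$,
\begin{equation}\label{eq:Uw}
 \|R_{s,t}F\|_{k,w}\le C\tau^\eta\|F\|_{k,w},\qquad
 \|U_{s,t}F\|_{k,w}\le C\|F\|_{k,w}.
\end{equation}
\end{lemma}

\begin{proof}
For $n\ge2$ put $t_i=s+i\tau/n$ and $J_i=U_{s,t_i}F$. Then
\[
 R_{s,t}F=\sum_{i=0}^{n-1}X_i,\qquad X_i\coloneqq P_{t-t_{i+1}}R_{t_i,t_{i+1}}J_i .
\]
The case $k=2$ follows from $\mathsf P(h)$ with $n=2$.

For $k=p$, recall the Burkholder--Rosenthal inequality
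\cite[Theorem~21.1]{Burkholder}. It bounds the $L^p$ norm of a sum of
martingale differences $d_i$ by a constant times the sum of the $L^p$ norm of
their conditional square function and $(\sum\|d_i\|_p^p)^{1/p}$. We apply it to
$X_i-\E[X_i\mid\F_{t_i}]$ and add back the conditional means. At each point
this gives
\begin{equation}\label{eq:rosenthal}
 \|R_{s,t}F\|_p\le C\sum_i\bigl\|\E[|X_i|^2\mid\F_{t_i}]\bigr\|_{p/2}^{1/2}
   +C\Bigl(\sum_i\|X_i\|_p^p\Bigr)^{1/p}.
\end{equation}
Applying $\mathsf P(h)$ to $\ind_\Gamma J_i$ for all $\Gamma\in\F_{t_i}$, we find
\begin{equation}\label{eq:cond}
 \E[|X_i|^2\mid\F_{t_i}]\le\tau^{2\eta}P_{t-t_{i+1}}Q_{\tau/n}|J_i|^2 .
\end{equation}
Let $M\ge1$ satisfy $M(2h)^\eta\le1$, and suppose that
\begin{equation}\label{eq:Lp-ind}
 \|R_{s,t}F\|_p^2\le M^2\tau^{2\eta}Q_\tau\|F\|_p^2
\end{equation}
holds on all intervals of length $\tau\le\tau_0\le2h$. Take an interval of
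length $\tau\le2h\wedge\frac{n}{n-1}\tau_0$. Then $\tau/n\le\tau_0$, and
$t_i-s\le\tau_0$ for $i<n$. Hence
\[
 \|J_i\|_p^2\le CQ_{t_i-s}\|F\|_p^2,\qquad
 \|X_i\|_p^2\le CM^2(\tau/n)^{2\eta}Q_\tau\|F\|_p^2 .
\]
With \eqref{eq:rosenthal} and \eqref{eq:cond}, this gives
\[
 \|R_{s,t}F\|_p\le C_1\bigl(n+Mn^{1/p-\eta}\bigr)\tau^\eta
   \bigl(Q_\tau\|F\|_p^2\bigr)^{1/2},
\]
where $C_1\ge1$ is independent of $n$ and $M$. Since $1/p=\eta/2$, we can fix $n$
with $C_1n^{1/p-\eta}\le1/2$. Put $M=2C_1n$, and take $h_0$ so that
$M(2h_0)^\eta\le1$. Then \eqref{eq:Lp-ind} extends from $\tau_0$ to
$2h\wedge\frac{n}{n-1}\tau_0$. It holds for some $\tau_0>0$ by
Lemma~\ref{lem:base}, and hence for all $\tau\le2h$.
\end{proof}

The next two lemmas share the following setting. Let $u$ be a solution on an
interval $[q,r]$ with $r-q\le2h$. Let $w$ be an $(r-q)$-weight, let $F\in\X_q$
satisfy $\|F\|_{p,w}\le1$, and put
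\[
 A\coloneqq\nabla f(u_r)U_{q,r}F .
\]
In the \emph{coupled case} we assume further that $(u,\hat u)$ is a coupled pair
on $[s,t]\supset[q,r]$, that $t-s\le2h$, and that \eqref{eq:close} holds. We then
put $\hat A\coloneqq\nabla f(\hat u_r)\hat U_{q,r}F$.

\begin{lemma}[Local integration by parts]\label{lem:ibp}
Let $0<\ell\le\frac12\sqrt{r-q}$, $\varrho\ge\ell$ and
$\cG=\cG^\varrho_{r-\ell^2}$. For every $y$,
\begin{equation}\label{eq:ibp1}
 \|\E[A(y)\mid\cG]\|_2\le C\ell^{-\kappa_1}w(y).
\end{equation}
In the coupled case we also have
\begin{equation}\label{eq:ibp2}
 \|\E[A(y)-\hat A(y)\mid\cG]\|_2\le C(1+\omega)\ell^{-\kappa_1}w(y)\zeta(y).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We build a control that steers the linearized equation to zero
at $(r,y)$.

Let $\theta\in(0,1/2]$, to be chosen. For $j\ge0$ put
\begin{gather*}
 \ell_j=\theta^j\ell,\qquad q_j=r-\ell_j^2,\qquad
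 I_j=(q_j,q_j+\ell_j^2/2],\qquad w_j(x)=\e^{|x-y|/\ell_j},\\
 E_j=B(y,\ell_j/2)\times(\ell_j/2,\ell_j),\qquad
 \chi_j(x)=\ell_j^{\alpha-d}\int_{E_j}\varphi_\rho(x-a)\,\mu(\d a,\d\rho).
\end{gather*}
By scaling, $\mu(E_j)=C\ell_j^{2d-\alpha}$ and $\chi_j(x)=\chi((x-y)/\ell_j)$.
Here $\chi\ge0$ is a fixed nonzero continuous function supported in $B(0,2)$.
For $r'\in I_j$ define the matrix
\[
 S_{r'}\coloneqq P_{r-r'}\bigl(\chi_j\sigma(u_{r'})\bigr)(y).
\]
We have $\ell_j^2/2\le r-r'\le\ell_j^2$. The last condition in \eqref{eq:K}
therefore gives $e\cdot S_{r'}e\ge1/C$ for unit vectors $e$, so that
$|S_{r'}^{-1}|\le C$. For $Z\in\X_{q_j}$ set
\begin{gather*}
 g_{r'}[Z]\coloneqq2\ell_j^{-2}S_{r'}^{-1}(P_{\ell_j^2}Z)(y),\qquad
 G_{r'}[Z]\coloneqq\chi_j\,\sigma(u_{r'})\,g_{r'}[Z],\\
 T_jZ\coloneqq U_{q_j,q_{j+1}}Z-\int_{I_j}U_{r',q_{j+1}}G_{r'}[Z]\d r' .
\end{gather*}
For $k\in\{2,p\}$ we have
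\begin{equation}\label{eq:g}
 \|g_{r'}[Z]\|_k+\|G_{r'}[Z]\|_{k,w_j}\le C\ell_j^{-2}\|Z\|_{k,w_j}.
\end{equation}

Suppose that $\|Z\|_{k,w_j}\le1$. Let $\bar Z$ be defined like $T_jZ$, with the
heat semigroup in place of $U$. By \eqref{eq:Uw} and \eqref{eq:g},
$\|T_jZ-\bar Z\|_{k,w_j}\le Ch^\eta$. The choice of $g$ gives
\begin{equation}\label{eq:zero}
 (P_{\ell_{j+1}^2}\bar Z)(y)=(P_{\ell_j^2}Z)(y)-\int_{I_j}S_{r'}g_{r'}[Z]\d r'=0 .
\end{equation}
Every heat kernel in the definition of $\bar Z$ has its time parameter in
$[\ell_j^2/4,\ell_j^2]$. Hence $\|\nabla\bar Z\|_{k,w_j}\le C/\ell_j$, and
\[
 \|\bar Z(x)-\bar Z(y)\|_k\le C\,\frac{|x-y|}{\ell_j}\,w_j(x)\le C\theta\,w_{j+1}(x).
\]
Average this bound against $p_{\ell_{j+1}^2}(y-x)\d x$ and use \eqref{eq:zero}.
The result is $\|\bar Z(y)\|_k\le C\theta$. Altogether
$\|T_jZ\|_{k,w_{j+1}}\le C_2(\theta+h^\eta)$, with $C_2$ independent of $\theta$.
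Since $H<1$, we can fix $\theta=1/C$ with $4C_2\theta^{1-H}\le1$. We then require
$h_0^\eta\le\theta$ and obtain
\begin{equation}\label{eq:contract}
 \|T_jZ\|_{k,w_{j+1}}\le\tfrac12\theta^H\|Z\|_{k,w_j},\qquad k\in\{2,p\}.
\end{equation}

Define $Z_0=U_{q,q_0}F$ and $Z_{j+1}=T_jZ_j$, and let $g=g[Z_j]$ on $I_j$. As
$w\le w(y)w_0$, we get
\begin{equation}\label{eq:Zj}
 \|Z_j\|_{p,w_j}\le C2^{-j}\theta^{Hj}w(y).
\end{equation}
Put
\[
 M_j\coloneqq\ell_j^{\alpha-d}\int_{I_j}\!\int_{E_j}g_{r'}\cdot\xi(\d r',\d a,\d\rho),
 \qquad M\coloneqq\sum_{j\ge0}M_j .
\]
The Burkholder--Davis--Gundy inequality gives
\begin{equation}\label{eq:Mj}
 \|M_j\|_k\le C\ell_j^{2-H}\sup_{r'\in I_j}\|g_{r'}\|_k,\qquad k\in\{2,p\}.
\end{equation}
By \eqref{eq:g} and \eqref{eq:Zj}, the series converges and
$\|M\|_p\le C\ell^{-H}w(y)$.

\smallskip\noindent\emph{Step 2.} We prove that
\begin{equation}\label{eq:bel}
 \E[A(y)\mid\cG]=\E[\Theta M\mid\cG],\qquad
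 \Theta\coloneqq f(r,y,u_r(y))-f\bigl(r,y,(P_{\ell^2}u_{q_0})(y)\bigr).
\end{equation}

Fix $n$. For the moment let $g$ be any bounded predictable process, and define
$M_j$ from it as above. Let $\xi^\varepsilon$ be $\xi$ shifted by the density
$\varepsilon\sum_{j<n}\ell_j^{\alpha-d}\ind_{I_j\times E_j}g$, and let
$u^\varepsilon$ be the solution started from $u_{q_0}$ and driven by
$\xi^\varepsilon$. By \eqref{eq:Wxi}, the shift adds the drift
$\varepsilon\chi_j\sigma(u^\varepsilon)g$ on $I_j$. Thus the derivative at
$\varepsilon=0$ is
\[
 \dot u_r=\sum_{j<n}\int_{I_j}U_{r',r}\bigl(\chi_j\sigma(u_{r'})g_{r'}\bigr)\d r' .
\]
Let $\mathcal D_\varepsilon$ be the Girsanov density that removes the shift. Its
derivative in $L^2$ at $\varepsilon=0$ is $-\sum_{j<n}M_j$. The new measure agrees
with $\mathbb P$ on $\F_{q_0}$, and the shift leaves the noise on
$\{\rho>\varrho\}$ unchanged. Hence, for bounded $\cG$-measurable $Y$,
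\[
 \E\Bigl[Y\mathcal D_\varepsilon\Bigl(f(r,y,u^\varepsilon_r(y))
   -f\bigl(r,y,(P_{\ell^2}u_{q_0})(y)\bigr)\Bigr)\Bigr]=\E[Y\Theta].
\]
Differentiation at $\varepsilon=0$ gives
\[
 \E\bigl[\nabla f(u_r)\dot u_r(y)\bigm|\cG\bigr]
 =\E\Bigl[\Theta\sum_{j<n}M_j\Bigm|\cG\Bigr].
\]
Both sides are linear and continuous in $g\in L^2(\d\mathbb P\,\d r')$. The
identity therefore holds for the process $g$ of Step 1. For that process the sum
defining $\dot u_r$ telescopes to $U_{q,r}F-U_{q_n,r}Z_n$. By \eqref{eq:Uw} and
\eqref{eq:Zj}, $U_{q_n,r}Z_n(y)\to0$ in $L^2$. This proves \eqref{eq:bel}.

By \eqref{eq:K} and \eqref{eq:bdg}, for each fixed $k$,
\begin{equation}\label{eq:Theta}
 \|\Theta\|_k\le K\|\I_{q_0,r}(f(u))(y)\|_k^\gamma\le c_kC\ell^{H\gamma}.
\end{equation}
Thus $\|\Theta M\|_2\le C\ell^{H\gamma-H}w(y)$, and \eqref{eq:ibp1} follows.

\smallskip\noindent\emph{Step 3.} We compare the formulas \eqref{eq:bel} for $u$
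and $\hat u$.

If $y\notin O$, then $\zeta(y)\ge1$ and \eqref{eq:ibp2} follows from
\eqref{eq:ibp1}. Let $y\in O$. Every ball $B(a,\rho)$ with $(a,\rho)\in E_j$
contains $y$. Hence $E_j\cap D=\emptyset$, and $M$ and $\hat M$ are integrals
against the same noise. Put $\Lambda\coloneqq(1+\omega)w(y)\zeta(y)$.

Since $f$ is bounded and $\gamma$-H\"older, any random vectors $X,X'$ satisfy
\begin{equation}\label{eq:holder4}
 \|f(r',x,X)-f(r',x,X')\|_4\le C\|X-X'\|_2^{\gamma/2}.
\end{equation}
On the support of $\chi_j$ we have $\beta^{\gamma/2}\le C\zeta(y)$. By
\eqref{eq:close}, we get there
$\|\sigma(u_{r'})-\sigma(\hat u_{r'})\|_4\le C\zeta(y)$, and so also
$\|S_{r'}^{-1}-\hat S_{r'}^{-1}\|_4\le C\zeta(y)$. H\"older's inequality gives
\begin{equation}\label{eq:gdiff}
 \|g_{r'}[Z]-\hat g_{r'}[Z]\|_2+\|G_{r'}[Z]-\hat G_{r'}[Z]\|_{2,w_j}
 \le C\ell_j^{-2}\zeta(y)\|Z\|_{p,w_j}.
\end{equation}
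In $T_j-\hat T_j$, write $UG-\hat U\hat G=U(G-\hat G)+(U-\hat U)\hat G$. Since
$\ell_j^2\le t-s$ and $\theta\le1/2$, we have $w_j\zeta\le\zeta(y)w_{j+1}$. The
definition of $\omega$, together with \eqref{eq:Uw}, \eqref{eq:g} and
\eqref{eq:gdiff}, then shows that
\[
 \|(T_j-\hat T_j)Z\|_{2,w_{j+1}}\le C(1+\omega)\zeta(y)\|Z\|_{p,w_j}.
\]
Let $d_j=\|Z_j-\hat Z_j\|_{2,w_j}$. As $2\ell\le\sqrt{r-q}$, we have
$w\zeta\le w(y)\zeta(y)w_0$, and so $d_0\le\Lambda$. Next,
$Z_{j+1}-\hat Z_{j+1}=T_j(Z_j-\hat Z_j)+(T_j-\hat T_j)\hat Z_j$. By
\eqref{eq:contract} and \eqref{eq:Zj},
\[
 d_{j+1}\le\tfrac12\theta^Hd_j+C2^{-j}\theta^{Hj}\Lambda,
 \qquad\text{whence}\qquad d_j\le C(1+j)2^{-j}\theta^{Hj}\Lambda .
\]
By \eqref{eq:g} and \eqref{eq:gdiff}, the two controls differ on $I_j$ by at most
$C\ell_j^{-2}(1+j)2^{-j}\theta^{Hj}\Lambda$ in $L^2$. Summing as in \eqref{eq:Mj},
we obtain
\[
 \|M-\hat M\|_2\le C\ell^{-H}\Lambda .
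\]

By \eqref{eq:Theta}, \eqref{eq:holder4} and \eqref{eq:close},
\[
 \|\Theta-\hat\Theta\|_4\le C\min\{\ell^{H\gamma},\beta(y)^{\gamma/2}\}
 \le C\ell^{H\gamma-\nu}\beta(y)^{\nu/(2H)}\le C\ell^{H\gamma-\nu}\zeta(y).
\]
Let $\Gamma=\{|\Theta|>\ell^{H\gamma-\nu}\}$. On $\Gamma$ we have
$|\Theta|\le|\Theta|\,(|\Theta|\ell^{\nu-H\gamma})^{2/\nu}$. Hence
\eqref{eq:Theta} gives
$\|\Theta\ind_\Gamma\|_4\le C\ell^{H\gamma+2}\le C\ell^{H\gamma}\zeta(y)$, where
we used $\ell^2\le t-s\le\zeta$. Therefore
\[
 \|\Theta M-\hat\Theta\hat M\|_2
 \le\|\Theta-\hat\Theta\|_4\|\hat M\|_4+\ell^{H\gamma-\nu}\|M-\hat M\|_2
   +\|\Theta\ind_\Gamma\|_4\|M-\hat M\|_4
 \le C\ell^{-\kappa_1}\Lambda .
\]
In view of \eqref{eq:bel}, this proves \eqref{eq:ibp2}.
\end{proof}

\begin{lemma}[Decorrelation]\label{lem:decor}
We have $A\prec(r-q,Cw)$. In the coupled case,
$A-\hat A\prec(r-q,C(1+\omega)w\zeta)$.
\end{lemma}

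\begin{proof}
Fix $y\ne y'$. For $i\ge0$ put
\[
 \varrho=\tfrac14\bigl(|y-y'|\wedge\sqrt{r-q}\bigr),\qquad
 \lambda_i=2^{-i}\varrho^{1/(1-\nu)},\qquad r_i=r-\lambda_i^2,\qquad
 \cG_i=\cG^\varrho_{r_i}.
\]
Let $\mathcal H_i(y)$ be generated by $\Xi$ on
$(r_i,r_{i+1}]\times B(y,2\varrho)\times(0,\varrho]$. The three $\sigma$-fields
$\cG_i$, $\mathcal H_i(y)$ and $\mathcal H_i(y')$ are independent, and all are
contained in $\cG_{i+1}$.

\smallskip\noindent\emph{Step 1.} We find a
$\cG_i\vee\mathcal H_i(y)$-measurable variable $X_i(y)$ with
\begin{equation}\label{eq:local}
 \|\E[A(y)\mid\cG_{i+1}]-X_i(y)\|_2\le C\lambda_i^{2-\kappa_1}w(y).
\end{equation}

Enlarge the space and the family $\Xi$ by a new independent white noise $\xi''$.
The symbols $\cG_i$ and $\mathcal H_i(y)$ keep their meaning from before the
enlargement. Let $\check u$ start from $u_{r_i}$ at time $r_i$, with $\xi$
replaced by $\xi''$ on the set
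$\{(a,\rho):|a-y|\ge2\varrho,\ \rho\le\varrho\}$. Then $(u,\check u)$ is a coupled
pair on $[r_i,r]$ for the ball $B(y,\varrho)$. Since $\lambda_i^2\le h$,
$\mathsf P(h)$ shows that this pair satisfies \eqref{eq:close} and that its
constant $\omega$ is at most $1$. As $\varrho/\lambda_i\ge\lambda_i^{-\nu}$, its
weight $\zeta$ takes at $y$ the value
\[
 \lambda_i^2+\exp\bigl(-\nu\varrho/(2\lambda_i)\bigr)\le C\lambda_i^2 .
\]
Let $F'=U_{q,r_i}F$, so that $\|F'\|_{p,w}\le C$, and put
$\check A=\nabla f(\check u_r)\check U_{r_i,r}F'$. Apply \eqref{eq:ibp2} on the
enlarged space, on $[r_i,r]$, with $\ell=\lambda_{i+1}$. The $\sigma$-field in
that estimate contains $\cG_{i+1}$. Conditioning further gives \eqref{eq:local}
with $X_i(y)\coloneqq\E[\check A(y)\mid\cG_{i+1}]$.

Let $\mathcal K$ be generated by $\xi''$ and by $\xi$ on
$(r_{i+1},r]\times\R^d\times(0,\varrho]$. Then $\check A(y)$ is measurable with
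respect to $\cG_i\vee\mathcal H_i(y)\vee\mathcal K$, and $\mathcal K$ is
independent of $\cG_{i+1}$. Hence $X_i(y)$ has the required measurability.

\smallskip\noindent\emph{Step 2.} We sum over the scales.

Let $(B,\psi)$ be either $(A,w)$ or $(A-\hat A,(1+\omega)w\zeta)$, and consider
one scalar component. Put $B_i=\E[B\mid\cG_i]$ and $\Delta_i=B_{i+1}-B_i$.
Lemma~\ref{lem:ibp} gives
\[
 \|B_i(y)\|_2+\|\Delta_i(y)\|_2\le C\lambda_i^{-\kappa_1}\psi(y).
\]
Apply Step 1 to $A$, and in the second case also to $\hat A$. Then subtract
conditional means given $\cG_i$. We obtain a
$\cG_i\vee\mathcal H_i(y)$-measurable variable $Y_i(y)$ with
$\E[Y_i(y)\mid\cG_i]=0$ and
\[
 \|\Delta_i(y)-Y_i(y)\|_2\le C\lambda_i^{2-\kappa_1}w(y)
 \le C4^{-i}\lambda_i^{-\kappa_1}\psi(y).
\]
Here we used $\lambda_i^2\le4^{-i}(r-q)$ and, in the second case, $r-q\le\zeta$.
The same construction applies at $y'$. Conditional independence gives
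$\E[Y_i(y)Y_i(y')]=0$, and so
\[
 |\E[\Delta_i(y)\Delta_i(y')]|\le C4^{-i}\lambda_i^{-2\kappa_1}\psi(y)\psi(y').
\]
The mild equations show that $B(y)$ is measurable with respect to
$\bigvee_i\F_{r_i}$. Thus $B_i(y)\to B(y)$ in $L^2$. By the orthogonality of
martingale increments and $\kappa_1<1$,
\[
 |\E[B(y)B(y')]|\le|\E[B_0(y)B_0(y')]|+\sum_{i\ge0}|\E[\Delta_i(y)\Delta_i(y')]|
 \le C\lambda_0^{-2\kappa_1}\psi(y)\psi(y').
\]
Finally $\lambda_0^{-2\kappa_1}=\varrho^{-2\kappa}$.
\end{proof}

Lemma~\ref{lem:decor} uses a $p$-th moment of $F$. Conditioning removes this
loss.

\begin{lemma}\label{lem:L2}
If $0<\tau=t-s\le2h$ and $F\in\X_s$, then, along every solution,
\[
 \nabla f(u_t)U_{s,t}F\prec\bigl(\tau,\,C(Q_\tau\|F\|_2^2)^{1/2}\bigr).
\]
\end{lemma}

\begin{proof}
First let $u_s$ and $F$ be deterministic, with $F$ bounded and not zero almost
everywhere. Put $q=s+4\tau/5$ and $w=(Q_{q-s}|F|^2)^{1/2}$. The function $\log w$
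is Lipschitz with constant $2/\sqrt{q-s}=1/\sqrt{t-q}$, so $w$ is a
$(t-q)$-weight. Lemma~\ref{lem:Lp} gives $\|U_{s,q}F\|_{p,w}\le C$. The claim
follows from Lemma~\ref{lem:decor} on $[q,t]$, since $Q_{q-s}\le CQ_\tau$.

For random $u_s$ and bounded random $F$, condition on $\F_s$. The later noise is
independent of $\F_s$, so the deterministic case bounds the conditional
expectations, with $\psi=C(Q_\tau|F|^2)^{1/2}$. Taking expectations and using the
Cauchy--Schwarz inequality proves the claim. For general $F\in\X_s$, truncate $F$
and pass to the limit with Lemma~\ref{lem:base}.
\end{proof}

\begin{lemma}\label{lem:defect}
Assertion \textnormal{(iii)} of Proposition~\ref{prop:linear} holds for
$\tau=t-s\le2h$.
\end{lemma}

\begin{proof}
Let $M$ be the supremum of $(r-q)^{-H/2}\|v_r-\Phi_{q,r}v_q\|_{2,w}$ over
$s\le q<r\le t$. We have
\begin{equation}\label{eq:defect}
 v_r-\Phi_{q,r}v_q=\mathcal E_{q,r}+\I_{q,r}(B),\qquad
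 B_{r'}\coloneqq f(v_{r'})-f(\Phi_{q,r'}v_q).
\end{equation}
Since $f$ is bounded and $\inf w>0$, \eqref{eq:bdg} shows that $M<\infty$.

Fix $q<r'<r$. Put $q_j=r'-2^{-j}(r'-q)$ and
$\tau_j=q_{j+1}-q_j=r'-q_{j+1}$, and let $Y_j=f(\Phi_{q_j,r'}v_{q_j})$. As $M$ is
finite, $Y_j\to f(v_{r'})$ in $\|\cdot\|_{2,w}$. Hence
$B_{r'}=\sum_{j\ge0}(Y_{j+1}-Y_j)$, with convergence for $\N_{r-r'}$. The fields
$Y_{j+1}$ and $Y_j$ come from two exact solutions on $[q_{j+1},r']$. Their initial
values differ by
\[
 F_j=v_{q_{j+1}}-\Phi_{q_j,q_{j+1}}v_{q_j}\in\X_{q_{j+1}},\qquad
 \|F_j\|_{2,w}\le M\tau_j^{H/2}.
\]
By \eqref{eq:ftc}, Minkowski's inequality, Lemma~\ref{lem:L2} and \eqref{eq:N},
\[
 \N_{r-r'}(Y_{j+1}-Y_j)\le CM\tau_j^{H/2}(r-r')^{-\alpha/4}
   \bigl((r-r')^{-\kappa/2}+\tau_j^{-\kappa/2}\bigr)w .
\]
The sum over $j$ converges because $\kappa<H$, and it gives
\[
 \N_{r-r'}(B_{r'})\le CM(r-q)^{H/2}(r-r')^{-\alpha/4}
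   \bigl((r-r')^{-\kappa/2}+(r'-q)^{-\kappa/2}\bigr)w .
\]
Insert this in \eqref{eq:defect} by means of Lemma~\ref{lem:conv}(ii) and
\eqref{eq:beta}. The result is $M\le1+CM\tau^{2\eta}$. If
$C(2h_0)^{2\eta}\le1/2$, then $M\le2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Assume $\mathsf P(h)$ with $h\le h_0$, and let $\tau=t-s\le2h$.

\emph{(i)} We have $R_{s,t}F=\I_{s,t}(\nabla f(u)U_{s,\cdot}F)$ and
$P_{t-r}Q_{r-s}\le CQ_\tau$. Lemmas~\ref{lem:L2} and \ref{lem:conv}(iii) give
\[
 \|R_{s,t}F\|_2^2\le C\tau^{4\eta}Q_\tau\|F\|_2^2 .
\]
This implies (i) once $C(2h_0)^{2\eta}\le1$.

\emph{(ii)} Take a coupled pair on $[s,t]$. By \eqref{eq:agree}, the defect of
$\hat u$ in the equation driven by $W$ is
$(\hat\I-\I)_{q,r}(\ind_{O^c}f(\hat u))$. By \eqref{eq:bdg}, its $L^2$ norm is at
most $C(r-q)^{H/2}\beta$. Lemma~\ref{lem:defect} with $w=C\beta$ gives
$\|\hat u_r-u_r\|_{2,\beta}\le2C\tau^{H/2}$. This proves \eqref{eq:close} for small
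$h_0$.

The coupled case of Lemma~\ref{lem:decor} is now available. Let $q,r,w,F$ be as
in the definition of $\omega$, with $\|F\|_{p,w}\le1$. At each time $r'\in(q,r)$,
both integrands in \eqref{eq:Jdiff} are $\prec(r'-q,C(1+\omega)w\zeta)$. For the
second one we use $\ind_{O^c}\le\zeta$. Lemma~\ref{lem:conv}(iii), applied to $W$
and to $\hat W$, gives
\[
 \omega\le C\tau^{2\eta}(1+\omega).
\]
Since $\omega<\infty$, we get $\omega\le1$ once $C(2h_0)^{2\eta}\le1/2$.

Thus $\mathsf P(h)$ implies $\mathsf P(2h)$ for all $h\le h_0$, and none of the
conditions on $h_0$ involved $C_f$. Starting from Lemma~\ref{lem:base}, we reach
$\mathsf P(h_0)$ after finitely many steps. Lemma~\ref{lem:defect} then gives
(iii).
\end{proof}

\section{Stability and pathwise uniqueness}\label{sec:stability}

We need the usual increment bound for stochastic convolutions; compare
\cite{SS}. If $k\ge2$ and $\sup_{r\le T}\|A_r\|_{k,1}\le1$, then, for $t,t'\le T$,
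\begin{equation}\label{eq:increments}
 \|\I_{0,t}(A)(x)-\I_{0,t'}(A)(x')\|_k\le c_{k,T}\bigl(|t-t'|+|x-x'|^2\bigr)^{H/4}.
\end{equation}
It is proved like \eqref{eq:bdg}, using $\alpha/2+H/2<1$ and the kernel bounds
\begin{align*}
 |p_\tau(\cdot+a)-p_\tau|&\le c\,(|a|^2/\tau)^{H/4}\bigl(p_{4\tau}(\cdot+a)+p_{4\tau}\bigr),\\
 |p_{\tau+\varepsilon}-p_\tau|&\le c\,(\varepsilon/\tau)^{H/4}(p_{\tau+\varepsilon}+p_{4\tau}).
\end{align*}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
\emph{Step 1.} We compare $v$ with the solutions for smooth coefficients.

Let $f_n$ be the convolution of $f$ in $z$ with a smooth probability density
supported in $B(0,1/n)$. Then $f_n$ satisfies \eqref{eq:K} with the same $K$, has
bounded derivatives in $z$, and obeys $|f_n-f|\le Kn^{-\gamma}$. Let $\Phi^n$ be
its flow, and put $u^n_t=\Phi^n_{0,t}u_0$. After an enlargement of the space we may
assume \eqref{eq:Wxi}. Proposition~\ref{prop:linear} applies to $f_n$, with $h_0$
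and $C$ independent of $n$. Both choices of $w$ are $1$-weights with $w\ge1$.

Put $\delta_n=n^{-\gamma}+\sup_{t\le T}\|V_t\|_{2,w}$, and let $0<r-q\le h_0$. The
defect of $v$ with respect to $f_n$ is $\I_{q,r}(f(v)-f_n(v)+V)$. By
\eqref{eq:bdg}, it lies in $\X_r$ and its $L^2$ norm is at most
$C\delta_n(r-q)^{H/2}w$. Proposition~\ref{prop:linear}(iii), with the weight
$C\delta_nw$, gives
\[
 \|v_r-\Phi^n_{q,r}v_q\|_{2,w}\le C\delta_n .
\]
Proposition~\ref{prop:linear}(i) and \eqref{eq:ftc} give
\[
 \|\Phi^n_{q,r}v_q-u^n_r\|_{2,w}\le C\|v_q-u^n_q\|_{2,w}.
\]
We add these bounds and iterate over at most $1+T/h_0$ intervals. Since
$1/h_0\le C$, we obtain
\begin{equation}\label{eq:approx}
 \sup_{t\le T}\|v_t-u^n_t\|_{2,w}\le\e^{C(1+T)}\bigl(\|v_0-u_0\|_{2,w}+\delta_n\bigr).
\end{equation}

\smallskip\noindent\emph{Step 2.} We let $n\to\infty$.

Use \eqref{eq:approx} with $w\equiv1$, $v=u^{n'}$ and $V=(f_{n'}-f)(u^{n'})$. It
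shows that $(u^n)$ is Cauchy for $\sup_{t\le T}\|\cdot\|_{2,1}$, for every $T$.
The limit $u$ has a version that is predictable for the filtration of $W$. By
H\"older continuity, $f_n(u^n)\to f(u)$ in the same norms. Hence $u$ satisfies the
mild equation, by \eqref{eq:bdg}. It has a continuous version by
\eqref{eq:increments} and Kolmogorov's criterion, so it is a strong solution.

Letting $n\to\infty$ in \eqref{eq:approx} proves \eqref{eq:stability}. With $V=0$
and $v_0=u_0$, it shows that every solution equals $u$ almost surely at each
point. Continuity gives indistinguishability.
\end{proof}

\section{Existence and uniqueness for unbounded coefficients}

We now assume only \condA{}. The constant in \eqref{eq:stability} is the
exponential of a polynomial in $K$, while the influence of distant points decays
exponentially. This allows us to truncate the coefficients.

Fix $u_0$, $T$ and a filtered space carrying $W$. Let $\pi_L$ be the projection of
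$\R^m$ onto the closed ball of radius $L\ge1$, and put
$f^L(t,x,z)=f(t,x,\pi_Lz)$. Then $f^L$ satisfies \condA{}(i), and it satisfies
\eqref{eq:K} with $K_L=2K_0L^{k_0+1}$. Let $u^L$ be its solution from
Theorem~\ref{thm:stability}. Let $\mathcal S_L$ consist of all $u^{L'}$ with
$L'\ge L$ and all solutions of \eqref{eq:spde} with the given $u_0$ and $W$.

\begin{lemma}\label{lem:trunc}
As $L\to\infty$, we have
$\sup_{v\in\mathcal S_L}\sup_{t\le T}\|v_t(x)-u^L_t(x)\|_2\to0$, locally
uniformly in $x$.
\end{lemma}

\begin{proof}
Let $v\in\mathcal S_L$, and let $\tilde f$ be its coefficient. Thus
$\tilde f=f^L$ on $\{|z|\le L\}$. The constants $c_k$ below may depend on $T$,
$u_0$ and $K_0$, but not on $v$ or $L$.

\emph{Step 1.} We bound the probability that $v$ becomes large in a ball.

By \condA{}(i), we can write $\tilde f(v)=B+B'v$, where
\[
 B=\ind_{\{|v|\le1\}}\tilde f(v),\qquad
 B'=\ind_{\{|v|>1\}}\tilde f(v)\otimes v/|v|^2
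\]
are predictable and bounded by $2K_0$. The affine equation with these
coefficients has a unique solution with bounded second moments, and its Picard
iterates converge in every $L^k$ by \eqref{eq:bdg}. Hence
\begin{equation}\label{eq:moments}
 \sup_{t\le T}\|v_t\|_{k,1}\le c_k,\qquad k\ge2 .
\end{equation}
Let $L>\sup|u_0|$ and $\varrho\ge1$, and define
$\tau_L=\inf\{t:\sup_{|x|\le\varrho}|v_t(x)|\ge L\}$. Apply
\eqref{eq:increments} and Kolmogorov's criterion on unit cubes, and then a union
bound. For all large $k$ this gives
\begin{equation}\label{eq:exit}
 \mathbb P(\tau_L\le T)\le c_k\varrho^dL^{-k}.
\end{equation}

\smallskip\noindent\emph{Step 2.} We modify $v$ after $\tau_L$ and apply the
stability estimate.

Let $g$ be a mollification of $f^L$ in $z$ with $|g-f^L|\le\e^{-\varrho}$. Picard
iteration gives a solution of
\[
 v'_t=P_tu_0+\I_{0,t}\bigl(\ind_{[0,\tau_L]}\tilde f(v)
   +\ind_{(\tau_L,\infty)}g(v')\bigr).
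\]
By the local property of stochastic integrals, $v'_t(x)=v_t(x)$ almost surely on
$\{t\le\tau_L\}$. Thus $v'_t=P_tu_0+\I_{0,t}(f^L(v')+V)$, where
\[
 V=\ind_{[0,\tau_L]}(\tilde f-f^L)(v)+\ind_{(\tau_L,\infty)}(g-f^L)(v').
\]
The first term vanishes for $|x|\le\varrho$. With \eqref{eq:moments}, this gives
$\|V_t(x)\|_2\le c_2\min\{1,\e^{|x|-\varrho}\}$. Choose $\varrho=L+cK_L^c(1+T)$,
with $c$ as in \eqref{eq:stability}. Theorem~\ref{thm:stability}, with
$w(x)=\e^{|x|}$, yields $\|v'_t(x)-u^L_t(x)\|_2\le c_2\e^{|x|-L}$. Using
\eqref{eq:moments} on the event $\{\tau_L\le T\}$, we conclude that
\[
 \|v_t(x)-u^L_t(x)\|_2\le c_2\e^{|x|-L}+c_4\,\mathbb P(\tau_L\le T)^{1/4}.
\]
Since $\varrho$ grows polynomially in $L$, \eqref{eq:exit} with a large $k$ shows
that the last term tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:trunc}, $u^L_t(x)$ converges in $L^2$, locally uniformly in
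$(t,x)$. The limit $u$ has a version that is predictable for the filtration of
$W$, and it satisfies \eqref{eq:moments}. At each point, $f^L(u^L)\to f(u)$ in
probability, and hence in $L^2$ by \eqref{eq:moments}. Dominated convergence in
\eqref{eq:bdg} shows that $u$ satisfies the mild equation. It has a continuous
version by \eqref{eq:increments}. Thus $u$ is a strong solution.

Any solution with the same noise and initial function belongs to every
$\mathcal S_L$. By Lemma~\ref{lem:trunc} and continuity, it is indistinguishable
from $u$. Finally, $u$ was obtained by successive limits in probability from
Picard iterates, whose joint law with $W$ does not depend on the underlying
space. Hence the law of $(u,W)$ is unique.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Barlow} M.~T. Barlow, One dimensional stochastic differential equations
with no strong solution, \emph{J. London Math. Soc. (2)} 26 (1982), 335--347.

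\bibitem{Bismut} J.-M. Bismut, \emph{Large Deviations and the Malliavin Calculus},
Birkh\"auser, 1984.

\bibitem{Burkholder} D.~L. Burkholder, Distribution function inequalities for
martingales, \emph{Ann. Probab.} 1 (1973), 19--42.

\bibitem{Dalang} R.~C. Dalang, Extending the martingale measure stochastic
integral with applications to spatially homogeneous s.p.d.e.'s,
\emph{Electron. J. Probab.} 4 (1999), no.~6.

\bibitem{Davie} A.~M. Davie, Individual path uniqueness of solutions of stochastic
differential equations, in \emph{Stochastic Analysis 2010}, Springer, 2011,
213--225.

\bibitem{EL} K.~D. Elworthy and X.-M. Li, Formulae for the derivatives of heat
semigroups, \emph{J. Funct. Anal.} 125 (1994), 252--286.

\bibitem{HM} M. Hairer and J.~C. Mattingly, Ergodicity of the 2D Navier--Stokes
equations with degenerate stochastic forcing, \emph{Ann. of Math.} 164 (2006),
993--1032.

\bibitem{Han} Y. Han, Weak uniqueness for the stochastic heat equation with
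nondegenerate diffusion: the full H\"older regime, arXiv:2611.07310, 2026.

\bibitem{LS} P.-S. Li and Z. Sun, Pathwise nonuniqueness among nonnegative
solutions to the density SPDE of super-Brownian motion, arXiv:2612.17220, 2026.

\bibitem{LXY} P.-S. Li, J. Xiong and X. Yang, Pathwise uniqueness for the
stochastic heat equation with a $3/4$-H\"older diffusion coefficient,
arXiv:2611.26544, 2026.

\bibitem{MaPe} T. Matsuda and N. Perkowski, An extension of the stochastic sewing
lemma and applications to fractional stochastic calculus, arXiv:2206.01686, 2022.

\bibitem{MMP} C. Mueller, L. Mytnik and E. Perkins, Nonuniqueness for a parabolic
SPDE with $\frac34-\varepsilon$-H\"older diffusion coefficients,
\emph{Ann. Probab.} 42 (2014), 2032--2112.

\bibitem{MP} L. Mytnik and E. Perkins, Pathwise uniqueness for stochastic heat
equations with H\"older continuous coefficients: the white noise case,
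\emph{Probab. Theory Related Fields} 149 (2011), 1--96.

\bibitem{MPS} L. Mytnik, E. Perkins and A. Sturm, On pathwise uniqueness for
stochastic heat equations with non-Lipschitz coefficients,
\emph{Ann. Probab.} 34 (2006), 1910--1959.

\bibitem{RS} T. Rippl and A. Sturm, New results on pathwise uniqueness for the
heat equation with colored noise, \emph{Electron. J. Probab.} 18 (2013), no.~77.

\bibitem{SS} M. Sanz-Sol\'e and M. Sarr\`a, H\"older continuity for the stochastic
heat equation with spatially correlated noise, in \emph{Seminar on Stochastic
Analysis, Random Fields and Applications III}, Birkh\"auser, 2002, 259--268.

\bibitem{Shap} A.~V. Shaposhnikov, Some remarks on Davie's uniqueness theorem,
\emph{Proc. Edinb. Math. Soc.} 59 (2016), 1019--1035.

\bibitem{Sturm} A. Sturm, On convergence of population processes in random
environments to the stochastic heat equation with colored noise,
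\emph{Electron. J. Probab.} 8 (2003), no.~6.

\bibitem{Walsh} J.~B. Walsh, An introduction to stochastic partial differential
equations, in \emph{Lecture Notes in Math.} 1180, Springer, 1986, 265--439.

\bibitem{YW} T. Yamada and S. Watanabe, On the uniqueness of solutions of
stochastic differential equations, \emph{J. Math. Kyoto Univ.} 11 (1971),
155--167.
\end{thebibliography}

\end{document}
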